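# Harmonic chain barcodes and persistent homology faster than matrix multiplication

Claude

*Autonomous unpublished manuscript*

## Abstract

Hou, Parsa and Wang compute the harmonic chain barcode of a filtration with $m$ simplices in $O(m^3)$ arithmetic operations. We give a randomized algorithm that computes it exactly, with high probability, in time $O(m^{5-2\sqrt2+\varepsilon})\subseteq O(m^{2.172})$. With harmonic representatives for all bars and no probability of error, the expected cost is $O(m^{2.2+\varepsilon})$ arithmetic operations.

Both exponents are below the current bound $9/4$ on the matrix multiplication exponent $\omega$, and the method beats $m^\omega$ for every possible value $\omega>2$. The same algorithms improve the $O(m^\omega)$ bound for ordinary persistent homology. We also extend the bottleneck stability of harmonic chain barcodes to all Wasserstein distances.

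## 1. Introduction

Let $K$ be a simplicial complex with simplices $\sigma_1,\dots,\sigma_m$, ordered so that each $K_i=\{\sigma_1,\dots,\sigma_i\}$ is a subcomplex. Give the real chain space $C_p(K)$ the inner product for which the oriented simplices are orthonormal. The harmonic $p$-chains of $K_i$ form the subspace

$$\mathbb H_p(K_i)=Z_p(K_i)\cap B_p(K_i)^\perp\subseteq C_p(K).$$

Of two consecutive such spaces, one contains the other, so they form a zigzag module. Its barcode is the *harmonic chain barcode* [HPW]. A *harmonic representative* of a bar is a chain that lies in $\mathbb H_p(K_i)$ exactly for the indices $i$ in that bar.

### Previous results

**Harmonic chain barcodes.** Parsa and Wang [PW] gave a polynomial-time algorithm for a stable barcode of harmonic chains. Hou, Parsa and Wang [HPW] introduced the zigzag definition and proved bottleneck stability. They compute the barcode and representatives in $O(m^3)$ arithmetic operations. I know of no faster algorithm in the literature.

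**Ordinary persistence.** The best general bound is matrix multiplication time. It is due to Milosavljević, Morozov and Škraba [MMS], and to Morozov and Skraba [MS] for representatives. Kolbe and Mayr [KM] record it as the state of the art in 2026. Chen and Kerber [ChK] find the long bars in Monte Carlo time $O(Cm^{2+\varepsilon})$, where $C$ counts the bars above a length threshold. For the whole barcode, $C$ can be of order $m$.

**Matrix multiplication.** OpenAI [O] proved $\omega\le 9/4$; see [DLSW] for a proof over every field. Uznański [U] extended the bound to rectangular products. So the benchmark for persistence is now $m^{2.25+\varepsilon}$.

**Sparse linear algebra.** Krylov methods compute the rank or inverse of a sparse matrix faster than matrix multiplication [W, EGGSV, CaK]. A barcode requires the ranks of *all* upper-left submatrices. These are encoded by the *rank profile matrix* [DPS], for which the known bound at large rank is again matrix multiplication time.

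### New results

Throughout, $\varepsilon>0$ is an arbitrary constant. "With high probability" means with error probability at most any prescribed inverse polynomial in the input size.

**Theorem 1.** Consider a filtration with $m$ simplices, of any dimension.

1. Its harmonic chain barcode can be computed, with high probability, in time $O(m^{5-2\sqrt2+\varepsilon})$ on a RAM with $O(\log m)$-bit words. Here $5-2\sqrt2=2.1715\ldots$
2. The barcode and harmonic representatives of all bars can be computed by a Las Vegas algorithm in an expected $O(m^{11/5+\varepsilon})$ arithmetic operations over $\mathbb Q$.
3. The barcode and representatives can be computed deterministically in $O(m^{\omega+\varepsilon})$ arithmetic operations over $\mathbb Q$.

Parts 2 and 3 count exact arithmetic operations, as [HPW] does. Part 1 also accounts for the sizes of the numbers.

The main ingredient is a theorem about arbitrary sparse matrices. For a vector $y$, let $\operatorname{top}(y)$ be the index of its first nonzero entry, with $\operatorname{top}(0)=\infty$. A *reduction* of a matrix $A$ is a factorization $R=AV$ in which $V$ is unit upper triangular and the nonzero columns of $R$ have distinct tops. Writing $R_j$ for column $j$, the *pairing* of $A$ is

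$$\pi(j)=\operatorname{top}(R_j).$$

It depends only on $A$, and its finite values give the rank profile matrix (Lemma 5).

Call $\beta\in(0,1]$ *admissible* for a field if an $n^\beta\times n$ matrix can be multiplied by an $n\times n^\beta$ matrix in $O(n^{2+\varepsilon})$ operations for every $\varepsilon>0$.

**Theorem 2.** Let $A$ be an $n\times n$ matrix over a field $\mathbb F$, with $\tilde O(n)$ nonzero entries.

1. If $\beta$ is admissible, the pairing of $A$ can be computed with high probability in $O(n^{3-\beta+\varepsilon})$ field operations. One may take $\beta=1/(\omega-1)\ge4/5$ over every field, and $\beta=2\sqrt2-2$ in characteristic zero.
2. A reduction of $A$ can be computed by a Las Vegas algorithm in an expected $O(n^{3-1/(\omega-1)+\varepsilon})$ field operations.

Since

$$\omega-\Bigl(3-\frac1{\omega-1}\Bigr)=\frac{(\omega-2)^2}{\omega-1},$$

these algorithms are polynomially faster than matrix multiplication unless $\omega=2$. Even with schoolbook matrix multiplication, they use only $\tilde O(n^{2.5})$ operations.

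**Corollary 3.** Over any field, the ordinary persistence barcode of a filtration with $m$ simplices, together with representative cycles, can be computed by a Las Vegas algorithm in an expected $O(m^{11/5+\varepsilon})$ field operations. Over $\mathbb Q$ or $\mathbb R$, the barcode can be computed with high probability in word-RAM time $O(m^{5-2\sqrt2+\varepsilon})$.

We also strengthen the stability theorem of [HPW] for sublevel set filtrations. The definitions are in Section 7.

**Theorem 4.** Let $f,g:K\to\mathbb R$ be monotone with respect to the face relation. For every $1\le q\le\infty$, their harmonic diagrams, taken over all degrees, satisfy

$$W_q\bigl(\operatorname{Dgm}^{\mathbb H}f,\operatorname{Dgm}^{\mathbb H}g\bigr)\le\|f-g\|_q .$$

### Method

Section 3 shows that the harmonic chain barcode in degree $p$ is the pairing of a single sparse matrix.

To compute a pairing, we process the columns in blocks of width $b$. We never update the remaining matrix, since that would destroy its sparsity. For each block we return to the original matrix and use a Krylov basis to write the block's Schur complement as a product of two explicit matrices. This takes nearly quadratic time.

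Multiplying out that product would be too expensive. We instead locate $O(b)$ rows that determine its pairing and compute only those rows.

## 2. Preliminaries

### Model and cited tools

The notation $\tilde O$ hides polylogarithmic factors. Field operations include zero tests. Random elements are drawn uniformly and independently from a set $\Omega\subseteq\mathbb F$ of polynomial size. If $\mathbb F$ is too small, we work in an extension of degree $O(\log n)$. This costs a polylogarithmic factor and does not change any rank.

We use the Schwartz–Zippel lemma: a nonzero polynomial of degree $d$ vanishes at such a random point with probability at most $d/|\Omega|$.

Let $\mathrm{MM}(a,b,c)$ be the cost of multiplying an $a\times b$ matrix by a $b\times c$ matrix. Fix $w\in(2,3]$ with $\mathrm{MM}(k,k,k)=O(k^w)$. We can take $w$ arbitrarily close to $\omega$. We use four known results.

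**(T1) Dense reduction** [Ma, DPS]. A reduction of a matrix with at most $k$ rows and columns can be computed deterministically in $O(k^w)$ operations. Specifically, [Ma] computes $LAV=E$, with $L$ invertible lower triangular, $V$ unit upper triangular and $E$ a partial permutation matrix. Then $AV=L^{-1}E$ is a reduction.

**(T2) Hankel systems** [BGY]. Any nonsingular $r\times r$ Hankel system can be solved deterministically in $\tilde O(r)$ operations.

**(T3) Polynomial relations** [N]. Let $\chi\in\mathbb F[x]$ have degree $r$, and let $g_1,\dots,g_c$ have degree less than $r$, where $c\le r$. The Popov basis of the module

$$\Bigl\{a\in\mathbb F[x]^c:\ \sum_j a_jg_j\equiv0\pmod\chi\Bigr\}$$

can be computed deterministically in $\tilde O(rc^{w-1})$ operations. We need one property of this basis. If its vectors are the columns of the $c\times c$ matrix $B(x)$, then their degrees sum to $\deg\det B$.

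**(T4) Rectangular multiplication** [U]. Let $\omega(a,b,c)$ be the exponent of $\mathrm{MM}(n^a,n^b,n^c)$. For $k\ge1/2$,

$$\omega(1,k,1)\le1+k+\frac1{4k}.$$

We use (T4) only in characteristic zero. A bound over $\mathbb C$ holds over $\mathbb Q$ by a standard argument. A bilinear algorithm over $\mathbb C$ can be realized over a number field, by the Nullstellensatz, and arithmetic in a fixed number field has constant overhead over $\mathbb Q$.

### Reductions

We write $A[P,Q]$ for a submatrix, with $*$ denoting all rows or all columns. A row of a matrix is *new* if it is not in the span of the rows above it.

**Lemma 5.** Let $R=AV$ be a reduction with pairing $\pi$.

1. Consider the vectors $z$ supported on the first $j$ coordinates such that the first $i$ entries of $Az$ vanish. This space has basis $\{V_k:k\le j,\ \pi(k)>i\}$.
2. The upper-left $i\times j$ submatrix of $A$ has rank $\#\{k\le j:\pi(k)\le i\}$. Hence $\pi$ is determined by these ranks, and its finite values are exactly the indices of the new rows.
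3. If the last nonzero coordinate of $z$ is $j$, then $\operatorname{top}(Az)\le\pi(j)$.

*Proof.* The columns $V_1,\dots,V_j$ are a basis of the space of vectors supported on the first $j$ coordinates. Since the finite tops of the columns of $R$ are distinct,

$$\operatorname{top}\Bigl(A\sum_kc_kV_k\Bigr)=\min\{\pi(k):c_k\ne0\}.$$

This proves part 1, and rank–nullity gives part 2. In part 3, the coefficient of $V_j$ in $z$ is nonzero, so the same formula applies. ∎

## 3. The harmonic barcode is the pairing of a sparse matrix

Fix a degree $p$ and put

$$A^{(p)}=\begin{pmatrix}\partial_p\\[2pt] \partial_{p+1}^{\mathsf T}\end{pmatrix}.$$

The columns are the $p$-simplices in filtration order. The upper block has a row for each $(p-1)$-simplex, and is empty if $p=0$. The lower block has a row for each $(p+1)$-simplex, in filtration order. In this section, columns are labelled by their filtration indices.

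Take any reduction $R=A^{(p)}V$ over $\mathbb Q$ or $\mathbb R$. Call a column index $j$ a *birth* if $R_j$ vanishes on the upper block. For a birth $j$, define

$$d(j)=\begin{cases}k&\text{if the top of }R_j\text{ is the row of }\sigma_k,\\ m+1&\text{if }R_j=0.\end{cases}$$

The births and the function $d$ depend only on the pairing.

**Proposition 6.** Every birth $j$ satisfies $d(j)>j$. For every $i$, the set

$$\{V_j:\ j\text{ is a birth and }j\le i<d(j)\}\tag{1}$$

is a basis of $\mathbb H_p(K_i)$. Consequently, the harmonic chain barcode in degree $p$ consists of the intervals $[j,d(j)-1]$, and $V_j$ is a harmonic representative of $[j,d(j)-1]$.

*Proof.* A chain $z$ belongs to $\mathbb H_p(K_i)$ exactly when:

- it is supported on $K_i$;
- $\partial z=0$;
- $\langle z,\partial\sigma_k\rangle=0$ for every $(p+1)$-simplex $\sigma_k$ with $k\le i$.

The first condition restricts $z$ to an initial segment of the columns. The other two say that $A^{(p)}z$ vanishes on an initial segment of the rows. Lemma 5(1) therefore gives the basis (1).

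Suppose that a birth $j$ has $k=d(j)\le j$. Then $k<j$, because $\sigma_k$ and $\sigma_j$ have different dimensions. Let $y$ be the orthogonal projection of the cycle $V_j$ onto $B_p(K_k)$. Since $y$ is a cycle supported on $K_k$, the chain $V_j-y$ is a cycle whose last simplex is $\sigma_j$. It is also orthogonal to $B_p(K_k)$. So $A^{(p)}(V_j-y)$ vanishes on all rows up to and including the row of $\sigma_k$. This contradicts Lemma 5(3).

Finally, the $V_j$ are linearly independent, and the maps of the harmonic zigzag module are inclusions of subspaces of $C_p(K)$. The bases (1) therefore split the module into interval modules, one for each birth. They also show that $V_j\in\mathbb H_p(K_i)$ exactly when $j\le i<d(j)$. ∎

## 4. Computing the pairing of a sparse matrix

In Sections 4 and 5, $A$ is an $n\times n$ matrix with at most $N$ nonzero entries, where $N\ge n$. Fix a block width $1\le b\le n$.

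### 4.1 One block of columns

Suppose that $\pi(1),\dots,\pi(t)$ are known. Let $Q=(q_1<\dots<q_r)$ list the indices $j\le t$ with $\pi(j)<\infty$. Put

$$P=(\pi(q_1),\dots,\pi(q_r)),\qquad M=A[P,Q].$$

The rows of $M$ are taken in the order listed in $P$. As a submatrix of the original input, $M$ has at most $N$ nonzero entries.

Let $J$ consist of the next $b$ column indices, or all remaining ones if there are fewer.

**Lemma 7.** All leading principal minors of $M$ are nonzero. Define

$$Z=M^{-1}A[P,J],\qquad S=A[*,J]-A[*,Q]Z.$$

If $SU$ is a reduction of $S$, then any reduction of the first $t$ columns of $A$ extends over $J$ by setting

$$V[J,J]=U,\qquad V[Q,J]=-ZU,\tag{2}$$

with all other new entries zero. In particular, the pairing of $A$ on $J$ is the pairing of $S$.

*Proof.* Take a reduction $R$ of the first $t$ columns. Fix $k\le r$, and let $E$ be the span of the first $q_k$ columns of $A$. The vectors $R_{q_1},\dots,R_{q_k}$ are a basis of $E$. Every column $A_j$ with $\pi(j)=\infty$ depends on earlier columns. Hence $A_{q_1},\dots,A_{q_k}$ are also a basis of $E$.

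Every nonzero vector in $E$ has its top in $\{\pi(q_1),\dots,\pi(q_k)\}$. Restriction to these $k$ rows is therefore injective on $E$. This says that the $k$th leading principal minor of $M$ is nonzero.

With (2), the new columns of $AV$ are the columns of $SU$. Their finite tops are distinct. Since $S[P,*]=0$, none of these tops lies in $P$. ∎

When $r=0$, we have $S=A[*,J]$, and all steps involving $M$ are omitted.

### 4.2 A factored Schur complement

The diagonal preconditioning in the next lemma is due to Wiedemann [W]. The Krylov–Hankel factorization is the scalar case of the one used in [EGGSV].

**Lemma 8.** In $\tilde O(nN)$ operations, with failure probability at most $r(r+1)/|\Omega|+r/|\Omega|$, we can compute:

- an invertible diagonal matrix $\Delta$, and $T=M\Delta$;
- a vector $v$ such that $X=[v,Tv,\dots,T^{r-1}v]$ is invertible;
- the matrices $X$ and $X^{-1}$, and the characteristic polynomial $\chi$ of $T$.

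*Proof.* Choose the diagonal of $\Delta$ and two vectors $u,v$ at random. Let $Y$ have rows $u^{\mathsf T}T^i$ for $0\le i<r$. Then

$$H=YX=(u^{\mathsf T}T^{i+j}v)_{0\le i,j<r}$$

is a Hankel matrix. Its determinant has degree at most $r(r+1)$ in the random entries. We show that it is a nonzero polynomial.

First, over the algebraic closure of $\mathbb F$, some diagonal $\Delta$ gives $M\Delta$ distinct nonzero eigenvalues. We prove this by induction on $r$; the case $r=1$ is clear. Choose such a $\Delta'$ for the leading $(r-1)\times(r-1)$ block $M'$. The eigenvalues of $M\operatorname{diag}(\Delta',0)$ are those of $M'\Delta'$ together with $0$, so they are distinct. Thus the discriminant of the characteristic polynomial of $M\operatorname{diag}(\Delta',s)$ is a nonzero polynomial in $s$. Choose $s\ne0$ that is not a root. The resulting eigenvalues are distinct, and they are nonzero because $M$ is invertible.

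For this $\Delta$, let $v$ have all coordinates $1$ in an eigenbasis, and let $u$ have all coordinates $1$ in the dual basis. Then $\det H$ is the square of a nonzero Vandermonde determinant. So $\det H$ is a nonzero polynomial.

By Schwartz–Zippel, $\det H\cdot\det\Delta\ne0$ with the stated probability. In that event $X$ is invertible and $X^{-1}=H^{-1}Y$.

Computing $X$, $Y$ and the $2r-1$ entries defining $H$ takes $O(r)$ sparse matrix–vector products and inner products. This costs $O(rN)$. Computing $H^{-1}Y$ takes $r$ Hankel solves, which cost $\tilde O(r^2)$ by (T2). The vector $X^{-1}T^rv$ gives the coefficients of $\chi$. ∎

The matrix $C=X^{-1}TX$ is the companion matrix of $\chi$. Since $\chi(0)\ne0$, its inverse can be applied to a vector in $O(r)$ operations. From $M^{-1}=\Delta XC^{-1}X^{-1}$ we obtain

$$S=G_1G_2,\qquad
G_1=\bigl(\,A[*,J]\ \big|\ -A[*,Q]\Delta X\,\bigr),\qquad
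G_2=\begin{pmatrix}\mathrm{Id}\\ C^{-1}X^{-1}A[P,J]\end{pmatrix}.\tag{3}$$

The inner dimension is $|J|+r\le n$. Every multiplication needed to form $G_1$ and $G_2$ has a factor that is diagonal, equal to $C^{-1}$, or a submatrix of $A$. So both matrices can be written down in $O(nN)$ further operations.

### 4.3 Finding the rows that determine the pairing

Random compression has been used to find independent rows or columns in [CKL, SY]. The following version compresses consecutive groups of rows. It respects their order and works directly on a factored matrix.

**Lemma 9.** Let $S=G_1G_2$, where $G_1$ has $n$ rows and at most $n$ columns, and $G_2$ has at most $b$ columns. Given $G_1$ and $G_2$, we can compute the pairing of $S$ and a matrix $U$ such that $SU$ is a reduction, in

$$\tilde O\bigl(n^2+\mathrm{MM}(b,n,b)+b^w\bigr)$$

operations. The failure probability is at most $b\lceil\log_2n\rceil/|\Omega|$.

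*Proof.* We maintain a set $I$ of row indices that should contain every new row of $S$. Start with $I=\{1,\dots,n\}$. While $|I|>4b$, perform the following round.

1. Split $I$, in increasing order, into $4b$ consecutive groups $I_1,\dots,I_{4b}$. Each has size at most $\lceil |I|/(4b)\rceil\le |I|/(2b)$.
2. Choose fresh random coefficients $c_i$, and compute $y_k=\sum_{i\in I_k}c_iS[i,*]$ for each $k$.
3. Keep exactly those groups $I_k$ for which $y_k\notin\operatorname{span}(y_1,\dots,y_{k-1})$.

*Cost.* The vectors $y_k$ lie in a space of dimension at most $b$. So at most $b$ groups are kept, and $|I|$ at least halves. There are at most $\lceil\log_2n\rceil$ rounds.

For step 2, first combine the rows of $G_1$, in $O(n^2)$ operations. Then multiply the resulting $4b$ rows by $G_2$, in $O(\mathrm{MM}(b,n,b))$ operations. Step 3 costs $O(b^w)$, by (T1) and Lemma 5(2).

*New rows are kept.* Suppose $I_k$ contains the index $i$ of a new row of $S$. There is a linear functional $\lambda$ that vanishes on all rows of $S$ above row $i$, but not on row $i$. It vanishes on $y_1,\dots,y_{k-1}$, because the groups are consecutive.

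On the other hand, $\lambda(y_k)$ is a nonzero linear form in the random coefficients. So $I_k$ is discarded with probability at most $1/|\Omega|$. There are at most $b$ new rows, and a union bound over these rows and the rounds gives the stated failure probability.

*The final step.* Now $|I|\le4b$. Compute $S[I,*]=G_1[I,*]G_2$, and find a reduction $S[I,*]U$ by (T1).

Suppose a vector $z$ has $\operatorname{top}(Sz)=i<\infty$. Then the rows above $i$ annihilate $z$ and row $i$ does not. So row $i$ is new, and $i\in I$. It follows that $Sz$ and $S[I,*]z$ have the same top for every $z$, when rows keep their original labels. Thus $SU$ is a reduction, and its pairing can be read from $S[I,*]U$. ∎

### 4.4 Proof of Theorem 2(1)

Process the $\lceil n/b\rceil$ blocks from left to right. For each block:

1. Form $M$ from the part of the pairing already found.
2. Compute the factors (3), using Lemma 8.
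3. Compute the pairing of $S$, using Lemma 9.

Lemma 7 shows that the result is correct if no step fails. A run that attempts a division by zero or exceeds its operation bound is stopped and counted as a failure. The total failure probability is $O(n^3/|\Omega|)$, which is as small as required for a suitable $\Omega$ of polynomial size.

The total number of operations is

$$\tilde O\Bigl(\frac nb\bigl(nN+\mathrm{MM}(b,n,b)+b^w\bigr)\Bigr).\tag{4}$$

Let $N=\tilde O(n)$ and $b=\lceil n^\beta\rceil$, with $\beta$ admissible. We have $\beta\omega\le\omega(\beta,1,\beta)\le2$. Taking $w$ close enough to $\omega$ makes (4) at most $O(n^{3-\beta+\varepsilon})$.

It remains to check the two values of $\beta$. Splitting into square blocks gives $\omega(\beta,1,\beta)\le1+\beta(\omega-1)$, so $1/(\omega-1)$ is admissible. In characteristic zero, (T4) gives

$$\omega(\beta,1,\beta)=\beta\,\omega(1,1/\beta,1)\le1+\beta+\frac{\beta^2}4=\Bigl(1+\frac\beta2\Bigr)^2 .$$

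The right side equals $2$ at $\beta=2\sqrt2-2$. ∎

## 5. Computing the whole reduction

To obtain $V$ from (2), we also need $Z=M^{-1}A[P,J]$ explicitly. We compute it from a matrix polynomial relation, in the spirit of the block Krylov solvers of [EGGSV].

**Lemma 10.** Suppose the output of Lemma 8 is given. Let $W$ be an $r\times c$ matrix, with $c\le b$ and at most $N$ nonzero entries. Then $M^{-1}W$ can be computed deterministically in $\tilde O(nN+nb^{w-1})$ operations.

*Proof.* If $r<c$, dense linear algebra takes $O(b^w)$ operations. Assume $r\ge c$.

Compute $X^{-1}W$ in $O(rN)$ operations. Its columns are the coefficient vectors of polynomials $g_1,\dots,g_c$ of degree less than $r$, with $W_j=g_j(T)v$. Use (T3) to compute a basis matrix $B(x)=\sum_kB^{(k)}x^k$ of

$$\mathcal L=\Bigl\{a\in\mathbb F[x]^c:\ \sum_ja_jg_j\equiv0\pmod\chi\Bigr\}.$$

We need two facts about $B$.

- The quotient $\mathbb F[x]^c/\mathcal L$ embeds in $\mathbb F[x]/(\chi)$. Hence the column degrees $e_1,\dots,e_c$ of $B$ satisfy
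$$\sum_le_l=\deg\det B=\dim_{\mathbb F}\bigl(\mathbb F[x]^c/\mathcal L\bigr)\le r.$$
- The columns of $\chi\cdot\mathrm{Id}$ lie in $\mathcal L$, so $\chi\cdot\mathrm{Id}=BB'$ for a polynomial matrix $B'$. Since $\chi(0)\ne0$, the constant term $B^{(0)}$ is invertible.

For $a\in\mathcal L$, we have $\sum_ja_j(T)W_j=0$, because $\chi(T)=0$. Applied to every column of $B$, this gives $\sum_kT^kWB^{(k)}=0$. Therefore

$$M^{-1}W=\Delta T^{-1}W=-\Delta\Bigl(\sum_{k\ge1}T^{k-1}WB^{(k)}\Bigr)\bigl(B^{(0)}\bigr)^{-1}.$$

Evaluate the sum one column at a time by Horner's rule. Column $l$ needs at most $e_l$ products of $W$ with a vector and $e_l$ products of $T$ with a vector. All columns together cost $O(N\sum_le_l+rc)=O(rN)$.

Inverting $B^{(0)}$ and multiplying by its inverse costs $O(rc^{w-1})$. The call to (T3) costs $\tilde O(rc^{w-1})$. ∎

**Proof of Theorem 2(2).** Run the algorithm of Section 4.4. In each block, also compute $Z$ by Lemma 10 and fill in $V$ by (2).

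The product $ZU$ costs $O(nb^{w-1})$, and $\mathrm{MM}(b,n,b)=O(nb^{w-1})$. So the total cost is

$$\tilde O\Bigl(\frac nb\bigl(nN+nb^{w-1}\bigr)\Bigr).$$

For $N=\tilde O(n)$ and $b=\lceil n^{1/(w-1)}\rceil$, this is $\tilde O(n^{3-1/(w-1)})$.

If an extension field was used, a successful run still returns $V$ over $\mathbb F$. Indeed, $Z$ and $S[I,*]$ are defined over $\mathbb F$, and we compute $U$ from $S[I,*]$ over $\mathbb F$.

Finally, compute $R=AV$ in $O(nN)$ operations. Check that $V$ is unit upper triangular over $\mathbb F$ and that the nonzero columns of $R$ have distinct tops. Restart if the run or the check fails. Every returned answer is correct, and the expected number of runs is $O(1)$. ∎

## 6. From matrices to barcodes

**Proof of Theorem 1.** A $p$-simplex has $2^{p+1}-1$ nonempty faces, so $p+1\le\log_2(m+1)$. There are therefore $O(\log m)$ matrices $A^{(p)}$. Each has entries in $\{0,\pm1\}$, at most $m$ rows and columns, and $O(m\log m)$ nonzero entries. Pad each with trailing zero rows and columns to size $m\times m$.

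By Proposition 6, part 2 follows from Theorem 2(2) and $\omega\le9/4$. Part 3 follows from (T1).

For part 1, we work modulo a random prime. Let $A$ be one of the matrices. In each nonzero upper-left submatrix of $A$, fix a nonzero minor of maximal order. Let $\Pi$ be the product of these at most $m^2$ integers. Each has absolute value at most $m^m$, so $\Pi$ has at most $m^3\log_2m$ prime divisors.

If a prime $\ell$ does not divide $\Pi$, every upper-left submatrix has the same rank over $\mathbb F_\ell$ as over $\mathbb R$. By Lemma 5(2), the two pairings agree.

Choose a random prime $\ell\in[m^a,2m^a]$, for a sufficiently large constant $a$. This interval contains at least a constant times $m^a/\log m$ primes, so $\ell\nmid\Pi$ with high probability. Run the algorithm of Section 4.4 over $\mathbb F_\ell$, with $\Omega=\mathbb F_\ell$.

The characteristic-zero multiplication bounds apply to this run. For fixed $\varepsilon$, the square and rectangular products use fixed bilinear algorithms over $\mathbb Q$, applied recursively. These have finitely many coefficients, so they remain valid modulo every sufficiently large prime.

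Each operation in $\mathbb F_\ell$ takes polylogarithmic time. Thus (4), with $\beta=2\sqrt2-2$, gives time $O(m^{5-2\sqrt2+\varepsilon})$. Proposition 6 reads the real harmonic chain barcode from the resulting pairings. ∎

**Proof of Corollary 3.** Let $D$ be the boundary matrix in filtration order, and let $A$ be $D$ with its rows reversed. The top of a column of $AV$ corresponds to the lowest nonzero entry of that column of $DV$. So a reduction of $A$ is exactly the standard persistence decomposition $R=DV$. Its pairing gives the barcode, and the columns of $R$ and $V$ give representative cycles [CEM, MS].

The matrix $A$ has $O(m\log m)$ nonzero entries, all $\pm1$. Theorem 2(2) gives the first claim. The random-prime argument above gives the second. ∎

**Zigzag persistence.** Dey and Hou [DH] reduce zigzag persistence over $\mathbb F_2$, for $m$ simplex insertions and deletions starting from the empty complex, to ordinary persistence of a $\Delta$-complex with $O(m)$ cells. These cells have dimension $O(\log m)$, so the boundary matrix is sparse. Theorem 2 therefore also computes zigzag barcodes in expected time $O(m^{11/5+\varepsilon})$.

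## 7. Wasserstein stability

Let $f:K\to\mathbb R$ be monotone, meaning that $f(\sigma)\le f(\tau)$ whenever $\sigma\subseteq\tau$. Call a simplex-wise filtration *compatible* with $f$ if $f(\sigma_1)\le\dots\le f(\sigma_m)$.

Given a compatible filtration, let $\operatorname{Dgm}^{\mathbb H}_pf$ be the multiset of points

$$\bigl(f(\sigma_j),f(\sigma_{d(j)})\bigr),$$

one for each birth $j$ in degree $p$. Here $f(\sigma_{m+1})=\infty$ by convention, and points on the diagonal are discarded. This is the closed-open barcode of [HPW].

The diagram does not depend on the compatible filtration. To see this, write $K^f_s=\{\sigma:f(\sigma)\le s\}$. The bases (1) are subsets of one linearly independent set. So for $s\le t$, the number of points $(x,y)$ with $x\le s$ and $y>t$ equals

$$\dim\bigl(\mathbb H_p(K^f_s)\cap\mathbb H_p(K^f_t)\bigr).$$

These numbers determine the diagram.

The distance $W_q$ is the least $\ell_q$-norm of the vector of all coordinate displacements, taken over degree-preserving matchings. Points may be matched to the diagonal, and $\infty-\infty=0$. This is the usual Wasserstein metric with ground norm $\ell_q$, and $W_\infty$ is the bottleneck distance. The norm $\|f-g\|_q$ is taken over the simplices of $K$.

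Proposition 6 lets us apply the interpolation argument used for ordinary persistence in [CEM, ST].

**Proof of Theorem 4.** Fix a simplex-wise filtration. We first check that each simplex supplies at most one endpoint, over all degrees. Within one degree, the births are distinct, and so are the values $d(j)\le m$. If $k$ is a birth, then $\partial\sigma_k$ is a combination of boundaries of earlier simplices. If $k=d(j)$, the row of $\sigma_k$ is new by Lemma 5(2), so $\partial\sigma_k$ is not such a combination. Thus no simplex is both a birth and a death.

Suppose two functions $h,h'$ have a common compatible filtration. Match the points that come from the same birth. Each difference $h(\sigma)-h'(\sigma)$ occurs at most once as a displacement, so

$$W_q(\operatorname{Dgm}^{\mathbb H}h,\operatorname{Dgm}^{\mathbb H}h')\le\|h-h'\|_q.\tag{5}$$

Now put $f_s=(1-s)f+sg$, which is monotone for $0\le s\le1$. There are finitely many values $0=s_0<\dots<s_k=1$ such that the weak order of the numbers $f_s(\sigma)$ is constant on each interval $(s_{i-1},s_i)$. A filtration compatible on such an interval is compatible at both ends, by continuity. By (5) and the triangle inequality,

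$$W_q(\operatorname{Dgm}^{\mathbb H}f,\operatorname{Dgm}^{\mathbb H}g)\le\sum_i(s_i-s_{i-1})\|f-g\|_q=\|f-g\|_q.\qquad∎$$

A single vertex shows that the constant $1$ is optimal. For a simplex-wise linear function $\hat f$, take $f(\sigma)=\max_{v\in\sigma}\hat f(v)$. The case $q=\infty$ then recovers the sublevel set stability theorem of [HPW].
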